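\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\FB}{\mathfrak B}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Obs}{Obs}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Proj}{Proj}

\title[Set-theoretic complete intersections in Stein manifolds]{Cycle classes, thickenings and set-theoretic complete intersections in Stein manifolds}
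\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed local complete intersection of pure codimension $r$ in a Stein manifold $Y$. We prove that (1) if the class of $X$ in $H^{2r}(Y,\Z)$ is torsion, then $X$ is the zero set of $r$ holomorphic functions; and (2) for irreducible $X$ this condition is also necessary. In particular, every equidimensional closed complex submanifold of $\C^n$ is a holomorphic set-theoretic complete intersection. This answers the analytic form of a question of M.~P.~Murthy in every dimension and codimension.
\end{abstract}

\maketitle

\section{Introduction}

An ideal of height $r$ with $r$ generators has trivial cycle class. This article is concerned with the converse, up to radical, for local complete intersections of arbitrary height.

\subsection{Cycle classes and set-theoretic generation}
For zero cycles the converse is well understood. M.~P.~Murthy \cite{Mu2} proved it on smooth affine varieties over algebraically closed fields. S.~Banerjee \cite[\S 3]{Ba} proved it over real affine algebras with few real points. Both arguments use M.~Boraty\'nski's thickening of an ideal, which is a quotient of a projective module of the right rank. In positive dimension the conormal bundle is a further obstruction, and one can only hope to generate the ideal up to radical. On affine space, where the cycle class always vanishes, this is the following question \cite{Mu1}.

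\begin{question}\label{Q}
Is every local complete intersection of codimension $r$ in affine space the zero set of $r$ functions?
\end{question}

The answer is affirmative for curves, by D.~Ferrand, L.~Szpiro and N.~Mohan Kumar \cite{Fe,Sz,MK}, and for surfaces over $\overline{\mathbb F}_p$ \cite{BMS,Da}. It is also affirmative when the conormal bundle is trivial \cite{Bo}. The analytic form of the question, in which holomorphic functions are allowed, was studied by C.~B\u anic\u a, O.~Forster and M.~Schneider \cite{BF,Sch}; the lectures \cite{For} treat both forms. The following theorem is typical of what was obtained.

\begin{theorem}[\cite{BF}]\label{BF}
A local complete intersection $X$ in a Stein space $Y$ is a set-theoretic complete intersection if $\dim X\le 3$ and $\dim Y>2\dim X$. So is a four-dimensional closed submanifold $X\subset\C^6$, provided that $c_1(X)^2$ is torsion.
\end{theorem}

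Such restrictions come from Ferrand's construction. It needs a line bundle quotient of the conormal bundle, and in large dimension there may be none. In Section \ref{S5} we prove the following.

\begin{theorem}\label{main}
Let $X$ be a closed local complete intersection subspace of pure codimension $r\ge1$ in a Stein manifold $Y$.
\begin{enumerate}[\quad(1)]
\item If $[X]\in H^{2r}(Y,\Z)$ is torsion, then $X$ is the zero set of $r$ holomorphic functions on $Y$.
\item If $X$ is irreducible, then the converse holds.
\end{enumerate}
In particular, Question \ref{Q} has an affirmative answer for entire functions on $\C^n$, for all $n$ and $r$.
\end{theorem}

The subspace $X$ may be singular, non-reduced, or of infinite topological type. The equations we produce need not be polynomials, even when $X$ is algebraic. The polynomial form of Question \ref{Q} is not settled here.

\subsection{Finite maps on vector bundles}
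The main step concerns the normal bundle alone. It says that the rational top Chern class is the only obstruction which survives thickening.

\begin{theorem}\label{local}
Let $N$ be a holomorphic vector bundle of rank $r\ge2$ on a Stein manifold, and suppose that $c_r(N)$ is torsion. Then there is a holomorphic map $\Phi:N\to\C^r$ such that the zero section is open and closed in $\Phi^{-1}(0)$. Moreover, $\Phi$ has the same multiplicity at the origin of every fibre.
\end{theorem}

The proof has three parts. In Section \ref{S4} we construct a family of ideals supported at the origin of $\C^r$. Its blow-up has fibres of dimension at most $r-1$, and over a finite complex on which $c_r(N)$ is torsion, the exceptional divisor $E$ satisfies $[E]^r=0$. The construction is by induction on the dimension of the complex: we blow up the origin and place the previous family at finitely many moving points of the exceptional divisor. This turns the obstruction to the next step into a homological one, which can be killed by Ferrand's construction. In Section \ref{S3} we show that $[E]^r=0$ gives a continuous family of $r$ forms with no common zero on $E$. Finally, the variety of all these data is an Oka manifold, so the family can be made holomorphic.

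Section \ref{S3} rests on two ideas from the literature. One is Vassiliev's method of simplicial resolutions, with which J.~Mostovoy \cite{Mo} and A.~Aumonier \cite{Au} extended G.~Segal's theorem \cite{Se2} on spaces of holomorphic maps. The other is the recent local characterization of Oka manifolds in \cite{A1}; see also \cite{A2} for its use on families of Lie groups.

\subsection{Notations}
Varieties are complex. In Sections \ref{S2}--\ref{S4} we fix $r\ge2$ and put $G=\mathrm{GL}_r\times\C^*$. A \emph{pair} $(N,L)$ consists of a vector bundle of rank $r$ and a line bundle, and we write $\lambda=c_1(L)$. The same letters denote the standard $G$-modules. For a $G$-variety $F$, the associated bundle with fibre $F$ is $F(N,L)$. The bundle of lines in $N$ is $\PP(N)$. On a projective bundle we put $\xi=c_1(\CO(1))$.

\section{Preliminaries}\label{S2}

\subsection{Oka manifolds}
A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighbourhood of a compact convex set in $\C^n$ is a uniform limit, on that set, of entire maps.

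\begin{theorem}[{\cite[Theorem 5.4.4]{F}}]\label{oka}
A holomorphic fibre bundle with Oka fibre over a Stein manifold has a holomorphic section whenever it has a continuous one.
\end{theorem}

A \emph{local spray} at $y\in Y$ is a holomorphic map $s:O\times\C\to Y$ with $s(\cdot,0)=\mathrm{id}$, where $O$ is a neighbourhood of $y$. Its \emph{direction} is $\partial_ts(y,0)$. The next criterion is due to An, Du, Guo, Wang and Xie; see \cite[Theorems 1.4 and 1.9]{A1}. We include a proof of the form that we need.

\begin{theorem}\label{crit}
Let $Y$ be a connected complex manifold and $\Sigma\subsetneq Y$ a closed analytic subset. Suppose that at each $y\notin\Sigma$ the directions of local sprays span $T_yY$. Then $Y$ is Oka.
\end{theorem}

\begin{proof}
We use the gluing lemma \cite[\S\S5.8--5.9]{F} in the following form. Let a compact convex set $C$ be covered by two open sets with Stein intersection. On each, let a sequence of holomorphic maps to $Y$ be given, depending holomorphically on a parameter $b$ in a polydisc $B$. Suppose that on the intersection the sequences have a common limit which is submersive in $b$. Then, for any $B'\Subset B$, their late terms glue near $C\times B'$ after changes of parameter tending to the identity. Any holomorphic map near $C$ is the value at $b=0$ of a family submersive in $b$, so we may always add such parameters.

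\emph{Step 1.} Let $P\subset\C^n$ be a closed polydisc with coordinates $(t,x)$, where $x$ runs over a disc $\Delta$. Let $f(t,x,b)$ be holomorphic near $P\times0$, with $f(P\times0)\not\subset\Sigma$. We claim that, on one fixed neighbourhood of $P\times0$, the map $f$ is a limit of maps which extend to arbitrarily large discs in $x$.

We use induction on $n$ and assume that $f$ is submersive in $b$. After enlarging $\Delta$ slightly, choose $t^0$ with $f(t^0,x_0,0)\notin\Sigma$ for all $x_0\in\partial\Delta$. For $(x,b)$ near $(x_0,0)$ we form a chain $f=f_0,\dots,f_l$ of maps submersive in $b$. First replace the coordinates of $t$ by those of $t^0$, one at a time. Then use local sprays whose directions form a basis to write
$$f(t^0,x,b)=s_m(\cdots s_1(f(t^0,x_0,b),w_1)\cdots,w_m),$$
with $w_i$ holomorphic in $(x,b)$, and replace $w_m,\dots,w_1$ by $0$, one at a time. The last map $f_l$ depends only on $b$. Making the $j$-th replacement linearly in a variable $a$ gives a map $H_j(t,x,b,a)$, equal to $f_{j-1}$ at $a=0$ and to $f_j$ at $a=1$. On a fixed domain, with $a$ near $\{0,1\}$, it is a limit of maps $H_j'$ which extend to arbitrarily large discs in $a$. For the $w_i$ this is clear. For the coordinates of $t$ it is the induction hypothesis, with parameter $(x,b)$.

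Divide $\partial\Delta$ into short arcs, each with such a chain on a neighbourhood. Attach long radial segments at the division points, and call the resulting set $T$. By Mergelyan's theorem a polynomial $p$ approximates the radial retraction $T\to\Delta$. Let $V_0$ be a thin neighbourhood of $T$. Cover the rest of each sector by thin bands $V_1,\dots,V_l$ parallel to $T$ and a remaining set $V_{l+1}$, so that only consecutive sets overlap and $p$ maps the bands into the domain of the chain. By Runge's theorem there are bounded holomorphic functions $a_j$ on $V_j$ which are close to $0$ on $V_{j-1}\cap V_j$ and close to $1$ on $V_j\cap V_{j+1}$. Take $f(t,p(x),b)$ on $V_0$, take $H_j'(t,p(x),b,a_j(x))$ on $V_j$, and take $f_l$ on $V_{l+1}$. With $p$ and the cover fixed, the errors on the overlaps can be made arbitrarily small. Gluing the sets of even index to those of odd index proves the claim.

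Apply the claim to each variable in turn and pass to the limit. It follows that maps near closed polydiscs are limits of entire maps. A map into $\Sigma$ is first perturbed.

\emph{Step 2.} We prove the same on $K\times P$, for $K\subset\C^n$ compact convex and $P$ any closed polydisc, by induction on $n$. We may take $K$ to be a polytope. By Step 1 it suffices to approximate a map $f$ near $K\times P$ by maps near $K'\times P$, where $K'$ is a polytope and $K=K'\cap\{\mathrm{Re}\,x\le0\}$. Let $t$ denote the coordinates other than $x$.

Divide the image of $K'\cap\{\mathrm{Re}\,x=0\}$ in the $x$-plane into short segments. The part of $K'\times P$ over the $i$-th segment lies in the interior of a set $\Pi_i$, a product of a convex set in $\C^{n-1}$ and a polydisc, near which $f$ is defined. Draw horizontal rays to the right from the division points. Consider the map $(t,x)\mapsto(a(x)t+v(x),p(x))$ defined as follows. It is the identity for $\mathrm{Re}\,x\le0$. Along each ray $p$ is constant, while $(a,v)$ contracts $t$, within a very short distance, to a point of the initial slice. Approximate it by a polynomial map $\Psi$ using Mergelyan's theorem. Over the boundary of the $i$-th region between the rays, $\Psi$ maps $K'\times P$ into $\Pi_i$. By induction $f$, with its parameter $b$, is approximated on $\Pi_i$ by an entire map $g_i$. Gluing $f\circ\Psi$ to the maps $g_i\circ\Psi$ completes the proof.
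\end{proof}

\subsection{Some homotopy theory}
The first lemma is a case of E.~Michael's selection theorem \cite[Theorem 1.2]{Mi}.

\begin{lemma}\label{select}
Let $K$ be a finite complex of dimension $\le m$. Let $T\to K$ be a map from a completely metrizable space which, locally on $T$, is a product projection whose fibre is a ball in a Banach space. If all fibres are non-empty and $(m-1)$-connected, then there is a continuous section.
\end{lemma}

\begin{lemma}\label{scale}
Given $n$ and $m$, there is an $a_0\geq1$ with the following property. For every multiple $a$ of $a_0$, every complex $K$ of dimension $\le m$ and all $x_i\in H^{2i}(K,\Z)$, $1\le i\le n$, some vector bundle of rank $n$ on $K$ has Chern classes $a^ix_i$.
\end{lemma}

\begin{proof}
The Chern classes give a map $BU(n)\to T=\prod_{i\le n}K(\Z,2i)$ whose homotopy fibre has finite homotopy groups. Let $\psi_a:T\to T$ be multiplication by $a^i$ on the $i$-th factor. The telescope of these maps is a rational space. Hence any class of positive degree on $T$ with finite coefficients is killed by some $\psi_a^*$. So some $\psi_{a_0}$ lifts through the first $m$ stages of the Moore--Postnikov tower, and then so does $\psi_a$ for each multiple $a$ of $a_0$.
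\end{proof}

Fix $D\ge3$. Let $F$ be a simply connected $G$-variety, and let $K$ be a complex with a pair $(N,L)$. We write
$$\Obs(F,K)\subset H^D(K,\pi_{D-1}F)$$
for the set of obstruction classes of sections of $F(N,L)$ over the $(D-1)$-skeleton. Pullback carries obstruction classes to obstruction classes. If $\dim K\le D$, then $F(N,L)$ has a section exactly when $0\in\Obs(F,K)$.

\subsection{Admissible varieties}

\begin{definition}
A \emph{tower} is a $G$-variety obtained from a point by finitely many operations of the following kinds:
\begin{enumerate}[\quad(a)]
\item passing to an equivariant torsor under an equivariant vector bundle;
\item removing an invariant closed subset of codimension at least $2$.
\end{enumerate}
A smooth irreducible quasi-projective $G$-variety is \emph{admissible} if it contains a tower as an invariant open subset.
\end{definition}

\begin{lemma}\label{lines}
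An admissible variety $F$ is simply connected. There are a smooth irreducible variety $H$ and a smooth morphism $\gamma:H\times\A^1\to F$ such that $h\mapsto\partial_t\gamma(h,0)$ is a dominant map $H\to TF$.
\end{lemma}

\begin{proof}
Both assertions pass from a dense open subset to $F$, so we may assume that $F$ is a tower. Neither operation changes the fundamental group. In (b), the preimage under $\gamma$ of the removed set has codimension at least $2$, and we avoid it by shrinking $H$. In (a), take $H$ affine. Then $\gamma$ has a lift $\wt\gamma$ to the torsor, and the pulled back vector bundle has generating sections $v_1,\dots,v_k$. We use the family $\wt\gamma+\sum(a_i+tb_i)v_i$, parametrized by $H\times\A^{2k}$.
\end{proof}

\section{Forms without common zeros}\label{S3}

Let $F$ be admissible and let $\CU$ be an equivariant vector bundle on $F$. Let $E\subset\Proj\Sym\CU$ be an invariant closed subset whose fibres $E_x$ all have dimension $r-1$. Fix integers $d,e\geq1$. Let $W$ be the variety of tuples $(x,f_1,\dots,f_r)$, where $f_1,\dots,f_{r-1}\in\Sym^d\CU_x$ and $f_r\in\Sym^e\CU_x$ have no common zero on $E_x$. In this section we show that $W$ is Oka, and we determine its fibres over $F$ up to homotopy in a range.

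Forgetting $f_r$ maps $W$ to the variety $S$ of tuples $(x,f_1,\dots,f_{r-1})$ with finitely many zeros on $E_x$. Let $\rho:Z\to S$ be the universal zero scheme, which is finite over $S$. We always take $e$ so large that
\begin{equation}\label{onto}
\Sym^e\CU\otimes\CO_S\longrightarrow\rho_*\CO_Z(e)\quad\text{is surjective.}
\end{equation}

A zero of $r-1$ forms on a reduced projective scheme is \emph{simple} if it is a smooth point at which the forms give local coordinates.

\begin{lemma}\label{codim}
Let $M\subset\PP^n$ be reduced of dimension $r-1$, and let $d>rm$. Among $(r-1)$-tuples of forms of degree $d$, the following sets have codimension $>m$:
\begin{enumerate}[\quad(1)]
\item those with infinitely many zeros on $M$;
\item those with no simple zero on some $(r-1)$-dimensional component.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M'$ be a union of many general hyperplane sections of $M$. No $r$ of them meet, so every curve in $M$ has at least $m+1$ points on $M'$. Forms of degree $d$ separate $m+1$ points, and $\dim M'=r-2$. Thus having $m+1$ zeros on $M'$ is a condition of codimension at least $m+1$.

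(2) Take a finite linear projection $M\to\PP^{r-1}$. Choose a grid $\{g_1=\dots=g_{r-1}=0\}\subset\A^{r-1}$ over which it is \'etale, where $g_i$ has $d-m$ distinct roots in the $i$-th coordinate. Let $h_i$ be any non-zero forms of degree $m$ on $\PP^{r-1}$. Since $(r-1)m<d-m$, their product is non-zero at some point of the grid. So $(g_ih_i)_i$ has a simple zero on every $(r-1)$-dimensional component. Hence the closed set (2), viewed in a product of projective spaces, misses a product of linear subspaces each of dimension $\ge m$. A subvariety of codimension $\le m$ would meet this product.
\end{proof}

\begin{proposition}\label{Woka}
If $d>r$, then $W$ is an Oka manifold.
\end{proposition}

\begin{proof}
By Lemma \ref{codim}, the variety $S$ is admissible. Take $\gamma:H\times\A^1\to S$ as in Lemma \ref{lines}. Outside a proper closed subset $\Delta\subset S$, the map $\rho$ is a topological covering. After shrinking $H$, we may assume that $\gamma^{-1}(\Delta)$ is finite over $H$ and that $\gamma(\cdot,0)$ is smooth. For $s$ in a dense Zariski open subset of $S$, the vectors $\partial_t\gamma(h,0)$ with $\gamma(h,0)=s$ span $T_sS$. We check the hypothesis of Theorem \ref{crit} at a point $w\in W$ above such an $s$.

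Fix such an $h$. On a small ball $O$ about $w$, choose a holomorphic map $\mu:O\to H$ such that $\mu(w)=h$ and $\gamma(\mu(\cdot),0)$ is the projection to $S$. Let $Z_O$ be the pullback of $Z$ to $O\times\C$; it is a Stein space. If $O$ is small, then $Z_O$ is a covering over $O\times\{|t|\ge R\}$ for some $R$. So it deformation retracts to its part over $O\times\{|t|\le R\}$. The compact part over $\{w\}\times\{|t|\le R\}$ is a deformation retract of an affine curve, and so has $H^2=0$. Hence $c_1(\CO(e))$ vanishes on $Z_O$ after shrinking $O$. Therefore $\CO(e)$ has a holomorphic generator $v$ on $Z_O$.

Shrinking $O$ again, the unit $f_r/v$ on the subspace $t=0$ has a logarithm. Extend it to a function $\varphi$ on $Z_O$. By Cartan's Theorem B and \eqref{onto},
$$v\exp\varphi=\wt f_r+tf\quad\text{on }Z_O,$$
where $\wt f_r$ and $f$ are holomorphic sections of $\Sym^e\CU$ over $O\times\C$, and $\wt f_r$ is any chosen extension of $f_r$. Then $(\gamma(\mu,t),\wt f_r+tf)$ is a local spray at $w$ whose direction lifts $\partial_t\gamma(h,0)$.

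For the vertical directions we keep the point of $S$ fixed. Given a local section $g$ of $\Sym^e\CU$, write in the same way $f_r\exp(tg/f_r)=f_r+tg+t^2f$ on the pullback of $Z$. The right side defines a local spray with direction $g$.
\end{proof}

Let $\CC_x$ be the space of continuous sections of $\CO(d)^{\oplus(r-1)}\oplus\CO(e)$ on the projective space over $x$ which have no zero on $E_x$.

\begin{proposition}\label{segal}
Fix $m$. If $d$, and then $e$, are large enough, the inclusion $W_x\subset\CC_x$ is $m$-connected for every $x\in F$.
\end{proposition}

\begin{proof}
Put $M=E_x$, with its reduced structure. We may assume that $m\ge2$.

\emph{Step 1: homology.} Fix $k\ge m+3$ and let $d,e\ge k$. Let $V$ be the space of holomorphic sections. Let $V'\supset V$ be the space of sections whose components have the form $P(z,\bar z)/|z|^{2l}$, with $P$ a bihomogeneous polynomial. As $l$ grows, these spaces increase and have dense union. Let $\Sigma$ denote the set of sections with a zero on $M$. It suffices to show that $H_i(V\setminus\Sigma)\to H_i(V'\setminus\Sigma)$ is bijective for $i\le m$.

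Let $v,v'$ be the real dimensions of $V,V'$. For a locally compact semialgebraic set $T$ over $V'$, the Thom class of $V\subset V'$ gives maps
\begin{equation}\label{gysin}
H_c^{v-i}(T\times_{V'}V)\longrightarrow H_c^{v'-i}(T).
\end{equation}
They are compatible with proper pullback and with the exact sequences of closed subsets. They are bijective for $T=V'$. For $T=V'\setminus\Sigma$ they are Poincar\'e dual to the maps in question.

Embed $M$ semialgebraically in a Euclidean space so that any $2k$ points are affinely independent. Let $R_j$ be the set of pairs $(f,p)$, where $f\in V'$ and $p$ lies in a simplex spanned by at most $j$ zeros of $f$ on $M$. Sections in $V$ take arbitrary values at any $k+1$ points. So for $j\le k$, the set $R_j\setminus R_{j-1}$ is a vector bundle over its space of points $p$, and each fibre maps linearly onto $V'/V$. Thus \eqref{gysin} is a Thom isomorphism for these sets, and hence it is bijective for $R_k$.

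The map $R_k\to\Sigma$ is proper, and its fibre is a simplex unless $f$ has more than $k$ zeros. The part of $R_k$ over such $f$ has dimension at most
$$v'-2r(k+1)+(2r-2)(k+1)+(k-1)=v'-k-3.$$
So this map is bijective on $H_c^{v'-i}$ for $i\le k$. The same holds over $V$. The five lemma completes Step 1.

\emph{Step 2: the fundamental group.} Let $S^\circ\subset S_x$ consist of the tuples with a simple zero on each $(r-1)$-dimensional component $M_j$ of $M$, and let $W^\circ\subset W_x$ be its preimage. By Lemma \ref{codim}, for large $d$ the variety $S^\circ$ is simply connected and we may replace $W_x$ by $W^\circ$.

By \eqref{onto}, the fibre of $W^\circ$ over $s$ is the complement of independent hyperplanes, one for each point of $Z_s$. The fundamental group of a general fibre maps onto $\pi_1W^\circ$ by \cite[Lemma 1.5]{No}. Hence $\pi_1W^\circ$ is abelian, and is generated by the loops which rotate the value of $f_r$ at one simple zero. The space of tuples with a marked simple zero on $M_j$ is connected. So the class $t_j$ of such a loop depends only on $j$.

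Over a small neighbourhood of any $s\in S^\circ$ we can follow a simple zero on $M_j$. By \eqref{onto} there is a local section of $\Sym^e\CU$ which is non-zero at this point and vanishes at the other points of $Z$. Adding multiples of it to $f_r$ defines a circle action whose orbits represent $t_j$. Thus, locally over $S^\circ$, the deck transformation $t_j$ of the universal cover $\wt W^\circ$ is fibrewise homotopic to the identity. The Leray spectral sequence with coefficients $\Q/\Z$ now shows that $\pi_1W^\circ$ acts nilpotently on each $H_i(\wt W^\circ,\Z)$.

\emph{Step 3.} The space $\CC_x$ is equivalent to the space of sections of an oriented $S^{2r-1}$-bundle on a complex of dimension $2r-2$. The Postnikov tower of this bundle shows that $\CC_x$ is connected and nilpotent, with $\pi_1=H^{2r-2}(M,\Z)$. Both fundamental groups are abelian, so by Step 1 the inclusion is bijective on $\pi_1$. Suppose that $\pi_i(\CC_x,W^\circ)$ is the first non-zero relative group, with $i\le m$. It is the relative homology group of the universal covers, and so is a nilpotent $\pi_1$-module. Its coinvariants are $H_i(\CC_x,W^\circ)=0$, which is a contradiction.
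\end{proof}

\begin{corollary}\label{lift}
Let $(N,L)$ be a pair on a finite complex $K$. Suppose that $F(N,L)$ has a section and that $\xi^r=0$ in $H^{2r}(E(N,L),\Q)$. Then $W(N,L)$ has a section for suitable $d>r$ and $e$.
\end{corollary}

\begin{proof}
The homotopy fibre of the $r$-th power $K(\Q,2)\to K(\Q,2r)$ is the rationalization of $\PP^{r-1}$, which is the telescope of its coordinatewise power maps. The space $E(N,L)$ has the homotopy type of a finite complex. Hence some $\CO(l)$, $l>0$, is pulled back from $\CO(1)$ by a continuous map $E(N,L)\to\PP^{r-1}$. If $l$ divides $d$ and $e$, powers of the coordinates give a section $\sigma$ of the family $\CC_x$ along the given section over $K$.

Consider the space of paths in the $\CC_x$ which start at $\sigma$ and end in $W_x$. It is open in a bundle of Banach affine spaces over $K$. Its fibres are $(\dim K-1)$-connected for large $d$ and $e$, by Proposition \ref{segal}. Now apply Lemma \ref{select}.
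\end{proof}

\section{Thickenings of the zero section}\label{S4}

In this section we construct the families $E$ to which Corollary \ref{lift} applies.

\begin{definition}
A \emph{model of weight $k\ge1$} is an admissible variety $F$, together with an invariant ideal $J\subset\CO_F[x_1,\dots,x_r]$ satisfying $(x)^n\subset J\subset(x)$ for some $n$, such that the following hold. Let $\pi:\Bl_J\to F\times\C^r$ be the blow-up, $E$ its exceptional Cartier divisor, and $\tau$ the Thom class of $N=\C^r$.
\begin{enumerate}[\quad(1)]
\item The fibres of $\pi$ have dimension at most $r-1$.
\item In $H_G^{2r}(\Bl_J,\Bl_J\setminus E;\Q)$ we have
\begin{equation}\label{model}
(k\lambda)^r-(k\lambda-[E])^r=k^r\pi^*\tau.
\end{equation}
\end{enumerate}
\end{definition}

The left side of \eqref{model} is divisible by $[E]$, so it is a class with supports in $E$. We shall need only $\lambda=0$ in the end, but the induction produces non-trivial $L$.

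\begin{theorem}\label{exist}
Given $q\ge1$ and $D$, there is a model $F$ such that $F(N,L)$ has a section for every pair with $q(c_r(N)-\lambda^r)=0$ on a complex of dimension $\le D$.
\end{theorem}

\subsection{Ferrand's construction}
A \emph{splitting} of a line bundle $\ell$ from a vector bundle $V$ is a pair of maps $\ell\to V\to\ell$ with composite the identity. The variety of splittings is an affine bundle over the complement of the zero section of $\ell^{-1}\otimes V$. So, if $V$ has rank at least $2$, passing to it preserves towers. A splitting $V=\ell\oplus V'$ gives finite flat power maps $V\to\ell^j\oplus V'$, which pull the Thom class back to $j$ times the Thom class. For $j=2$ this is Ferrand's doubling \cite{Fe}, which we call \emph{squaring} $\ell$.

\begin{lemma}\label{first}
A model exists.
\end{lemma}

\begin{proof}
Split a trivial line from $N$ and raise it to the power $2^{r-1}$. Next split off $L^{2r}\otimes\det N^{-1}$ and square it. The resulting bundle has determinant $L^{2r}$, so splitting off $r-1$ copies of $L^2$ identifies it with $(L^2)^{\oplus r}$. These choices form a tower $F$, which carries a finite flat map $N\to(L^2)^{\oplus r}$ of degree $2^r$. Let $J$ be the ideal of the preimage of the zero section. On the blow-up of that zero section, the Thom class is
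$$[E]\,c_{r-1}\big((L^2)^{\oplus r}/\CO(E)\big)=(2\lambda)^r-(2\lambda-[E])^r.$$
Blowing up commutes with flat pullback, so $F$ is a model of weight $2$.
\end{proof}

From now on fix $D\ge3$. Let $\Gamma_0$ be a point and $N_0=N$. Let $\Gamma_{j+1}$ be the variety of splittings of $\CO(-1)$ from $N_j$ over $\Gamma_j\times\PP^D$, and let $N_{j+1}$ be obtained by squaring this summand. On a complex of dimension $\le D+2r$ we shall want every line bundle to be available, so we enlarge $\PP^D$ here to $\PP^{D+2r}$. Any sequence of $j$ squarings on such a complex then gives a section of $\Gamma_j(N,L)$.

For a model $F$ of weight $k$, let $F[s]$ be the total space of $F(N_{rs},L^{2^s})$ over $\Gamma_{rs}$. It is admissible, as one sees by restricting to affine charts of the projective spaces. Pulling $J$ back by $N\to N_{rs}$ makes it a model of weight $2^sk$. We write $\iota:\pi_{D-1}F\to\pi_{D-1}F[s]$ for the map induced by the inclusion of a fibre.

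\subsection{Blowing up the origin}
Let $F$ be a model of weight $k$, with $(x)^n\subset J$. We construct a new model $F^+$. Put
$$\alpha_i=\frac{2^rc_i(N)-\binom ri(2\lambda)^i}{2^r-1},\qquad \alpha=\sum_{i=0}^{r-1}\alpha_i\xi^{r-1-i}.$$
Then $\alpha_0=1$. With $\eta=c_{r-1}(N/\CO(-1))$, we have on $\PP(N)$
\begin{equation}\label{alpha}
(2^r-1)\alpha=2^r\eta-\frac{(2\lambda+\xi)^r-(2\lambda)^r}{\xi}.
\end{equation}

Approximate $BG$ through dimension $D+2r$ by the product $K_0$ of a Grassmannian and a projective space. Let $a>rD$ be a sufficiently divisible multiple of $2^r-1$. By Lemma \ref{scale}, some bundle of rank $r-1$ on $K_0$ has Chern classes $a^i\alpha_i$. The $K$-theory of $K_0$ is generated by $G$-modules. So this bundle is the cokernel of an injection $A'\to A$ between the bundles associated to two $G$-modules, and we may take $\dim A'\ge D$. In particular, such an injection exists for every pair on a complex of dimension $\le D$. The cokernel $R$ of any injection $A'\to A$ has $c_i(R)=a^i\alpha_i$.

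Choose a multiple $u$ of $a$ with $ku>(r-1)an$, and put $b=(2^r-1)u^r/a^{r-1}$. On $\PP(N)$ set
$$\CE=R\otimes\CO(a),\qquad N'=\CE\oplus\CO(-b),\qquad L'=L^{2u}\otimes\CO(u).$$
Write $\lambda'=c_1(L')$. Since $\xi\eta=-c_r(N)$, we get in integral cohomology
\begin{equation}\label{state}
c_{r-1}(\CE)=a^{r-1}\alpha,\qquad c_r(N')-\lambda'^r=(2u)^r(c_r(N)-\lambda^r).
\end{equation}
The first of these classes is divisible by $a/(2^r-1)$.

Let $T$ be the variety whose points are a linear injection $A'\to A$ and a section $g\in H^0(\PP^{r-1},\CE)$ with finitely many zeros. The non-injective maps have codimension $r$, so $T$ is a tower by Lemma \ref{codim}. Over $T$, let $\wt N$ be the blow-up of the zero section of $N$. Let $y$ be the tautological section of $\CO(-1)$ on $\wt N$; its divisor is $P=\PP(N)$. The section $\sigma=(g,y^b)$ of $N'$ is fibrewise regular. If $\mathfrak a$ is its ideal, then $Z^\sharp=V(\mathfrak a^n)$ is finite and flat over $T$.

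We define $F^+$ to be the Weil restriction of $F(N',L')$ along $Z^\sharp\to T$. Thus a point of $F^+$ is a point of $T$ together with a section of $F(N',L')$ over its scheme $Z^\sharp$. We call this section the \emph{label}. On $\wt N$ over $F^+$, pulling $J$ back by the label and $\sigma$ defines an ideal of $\CO_{Z^\sharp}$, that is, an ideal $J'\supset\mathfrak a^n$. With $\beta:\wt N\to F^+\times\C^r$ the blow-up map, put
$$J^+=\beta_*\big(J'\cdot\CO(-kuP)\big).$$

\begin{proposition}\label{plus}
$(F^+,J^+)$ is a model of weight $2ku$.
\end{proposition}

\begin{proof}
The variety $F^+$ is quasi-projective and smooth over $T$. Each fibre is a product, over the zeros of $g$, of iterated affine bundles over $F$. So $F^+$ is irreducible. The same description shows that Weil restriction preserves complements of codimension at least $2$. It also carries torsors under vector bundles to such torsors. Hence $F^+$ is admissible. We have $(x)^{ku+bn}\subset J^+\subset(x)$.

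Locally on $F^+$, the ideal $J'$ contains $\mathfrak b=(g_1^n,\dots,g_{r-1}^n,y^{bn})$. Let $l\ge(r-1)an$. The Koszul resolution of $\mathfrak b(l)$ involves only sheaves $\CO(j)$ with $j\ge0$. So $\mathfrak b(l)$ is generated by sections relative to $\beta$, and $R^1\beta_*\mathfrak b(l)=0$. As $J'/\mathfrak b$ has finite support over the base, $J'(l)$ is relatively generated too. We apply this for $l=ku$ and $l=ku-1$, noting that $\CO(-P)=\CO(1)$ is relatively very ample. It follows that
$$\Bl_{J^+}=\Bl_{J'}\wt N,\qquad E^+=kuP+E',$$
where $E^+$ and $E'$ are the exceptional divisors of $J^+$ and $J'$.

To compute equivariant cohomology, we replace $F^+$ by an affine variety approximating its Borel construction. Then $Z^\sharp$ is a Stein subspace. So the label extends holomorphically to a neighbourhood of it, by \cite{Siu} and Cartan's Theorem B. There $J'$ is the pullback of $J$ by the extended label and $\sigma$, and $\Bl_{J'}$ is closed in the pullback of $\Bl_J$. Away from $Z^\sharp$ the ideal $J'$ is trivial. This proves condition (1).

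Now pull back \eqref{model}. The Thom class pulls back to the localized Euler class of $\sigma$, whose image with supports in $P$ is $b[P]c_{r-1}(\CE)$. By excision,
$$(k\lambda')^r-(k\lambda'-[E'])^r=(ku)^r(2^r-1)[P]\alpha.$$
On the other hand $k\lambda'=2ku\lambda-ku[P]$, and
$$(2ku\lambda)^r-(2ku\lambda-ku[P])^r=(ku)^r[P]\,\frac{(2\lambda+\xi)^r-(2\lambda)^r}{\xi}.$$
Adding these and using \eqref{alpha}, we obtain
$$(2ku\lambda)^r-(2ku\lambda-[E^+])^r=(2ku)^r[P]\eta.$$
Since $[P]\eta=\beta^*\tau$, this is condition (2).
\end{proof}

The next lemma explains what is gained by passing to $F^+$.

\begin{lemma}\label{transfer}
There is a homomorphism $\theta:\pi_{D-1}F\to\pi_{D-1}F^+$ with the following properties.
\begin{enumerate}[\quad(1)]
\item Let $K$ be a finite complex of dimension $\le D$, with a pair $(N,L)$ and an injection $A'\to A$. Give $p:\PP(N)\to K$ the pair $(N',L')$. If $o\in\Obs(F,\PP(N))$, then
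$$\theta\,p_*(c_{r-1}(\CE)\,o)\in\Obs(F^+,K).$$
\item If $\omega\in\pi_{D-1}F$ is zero in homology, then $\theta(\omega)$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a point of $F^+$ and a simple zero of its section $g$. Varying the label at this zero alone gives a map $F\to F^+$. The space of such choices is connected, so the homotopy class of this map is well defined. It induces $\theta$.

(1) We may take $K$ simplicial and all data semialgebraic. By Lemma \ref{codim} and general position, there is a semialgebraic family $g$ over $K$ with finite zero sets, which has only simple zeros outside a subset of dimension $<D$. Its zero set $Z\subset\PP(N)$ is a finite complex of dimension $\le D$, and $o|_Z\in\Obs(F,Z)$. So $F(N',L')$ has a section $\psi$ on $Z$ minus finitely many points $z_i$, whose local obstructions $\omega_i$ represent $o|_Z$. We may take each $z_i$ anywhere inside its $D$-simplex. Hence we may assume that the points $p(z_i)$ are distinct, lie in open $D$-simplices of $K$, and carry only simple zeros.

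Remove small balls about the $p(z_i)$. Over the rest of $K$, consider the labels whose values at the points of $Z$ lie in small geodesic balls about those of $\psi$. They form an open set with contractible fibres, which has a section by Lemma \ref{select}. Over the $i$-th ball $Z$ is a trivial covering, and the label extends on all sheets but one. So the local obstruction for $F^+$ is $\theta(\omega_i)$. Finally, multiplication by the localized Euler class of $g$, followed by $p_*$, sends the class of $z_i$ to the class of $p(z_i)$. It sends $o|_Z$ to $p_*(c_{r-1}(\CE)o)$. This proves (1).

(2) Fix a base point $*\in F$. Let $C_a$ be the space of configurations of at most $a$ distinct points $t_i\in(0,1)$ with labels $f_i\in F$, where a point labelled $*$ is deleted. The union of these spaces is equivalent to $\Omega\Sigma F$ \cite{Se1}, and they form its James filtration. As $a>D$, we have $\pi_{D-1}C_a=\pi_{D-1}\Omega\Sigma F$. The rational Hurewicz map of a loop space is injective, so $\omega$ is torsion in this group. It suffices to factor $\theta$ through $C_a$.

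Choose $\delta:F\to[0,1]$ with $\delta(*)=0$, and a map $\varphi:F\to F$ homotopic to the identity which sends $\{\delta<1\}$ to $*$. To a configuration of $j$ points attach, in affine coordinates, the section
$$g=\Big(z_1^{a-j}\prod_{i=1}^j\big(z_1-\delta(f_i)e^{\sqrt{-1}\,t_i}\big),\ z_2^a-1,\ \dots,\ z_{r-1}^a-1\Big).$$
It has no zeros at infinity. Put the constant label $\varphi(f_i)$ at $(\delta(f_i)e^{\sqrt{-1}\,t_i},1,\dots,1)$, and the constant label $*$ at all other zeros. Zeros collide only where $|z_1|<1$, and there all labels are $*$. So we get a continuous map $C_a\to F^+$, which induces $\theta$ on $C_1\simeq F$.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}
Let $\FB$ be the homotopy fibre of $q(c_r-\lambda^r):BG\to K(\Z,2r)$. It is a simply connected complex with finite skeleta, and
$$H^*(\FB,\Q)=\Q[c_1,\dots,c_r,\lambda]/(c_r-\lambda^r).$$
We need a model with a section over the $D$-skeleton $K$ of $\FB$. For $D\le2$ any model will do, since models are simply connected. Let $D\ge3$. By induction there are a model $F$ and a class $o\in\Obs(F,\FB)$.

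For a subgroup $\Lambda\subset\pi_{D-1}F$, call $F$ \emph{good modulo $\Lambda$} if some class in $\Obs(F,\FB)$ becomes torsion with coefficients in $\pi_{D-1}F/\Lambda$. Restriction from $\FB$ to $K$ is injective on $H^D$, and it identifies $\Obs(F,\FB)$ with $\Obs(F,K)$. So this condition can be tested on $K$. We make two observations, valid for any model.

\begin{enumerate}[(A)]
\item \emph{If $F$ is good modulo $0$, then $F^+$ has a section over $K$ for suitable $a$.} By \eqref{state}, the pair $(N',L')$ on $\PP(N)$ is pulled back from $\FB$. Choose $a/(2^r-1)$ divisible by the order of the torsion obstruction class. Then Lemma \ref{transfer}(1) gives $0\in\Obs(F^+,K)$.
\item \emph{If $F$ is good modulo $\Lambda$, then $F[s]^+$ is good modulo $\theta\iota\Lambda$.} Square the summand $\CO(-b)$ of $N'$ successively $rs$ times, and replace $L'$ by its $2^s$-th power. The resulting pair is pulled back from $\FB$. So $\Obs(F[s],\PP(N))$ contains a class which is torsion modulo $\iota\Lambda$. Now apply Lemma \ref{transfer}(1).
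\end{enumerate}

If $D$ is odd, then $H^D(\FB,\Q)=0$, and (A) finishes the proof. So let $D=2m$.

\emph{Step 1: a test manifold.} Let $Q_0$ be a point with the trivial bundle $V_0$ of rank $2$. Put $Q_{j+1}=\PP(V_j)$, and obtain $V_{j+1}$ by topologically splitting off the tautological line and squaring it. Then $c_2(V_j)=0$ for all $j$. Let $h_j=c_1(V_j)$, and let $x$ be the class of the tautological line. We have $h_{j+1}=h_j+x$ and $x^2=xh_j$. By induction,
$$h_{j+1}^{j+1}=(2^{j+1}-1)xh_j^j\ne0.$$
Give the closed oriented $D$-manifold $Q=Q_m$ the pair with $N=V_m\oplus\CO^{r-2}$ and $L$ trivial. Then $c(N)=1+h$ with $h^m\ne0$. Moreover, $N$ is obtained from the trivial bundle by $rm$ squarings, if we first square a trivial line $(r-1)m$ times.

\emph{Step 2: obstructions on $Q$.} Put $s=(r-1)m$, $F_1=F[s]^+$ and $\kappa=2^r/(2^r-1)$. Over $Q$ we have $c(R)=1+a\kappa h$. The cohomology of $Q$ is torsion free, so Chern classes determine stable classes of bundles. Hence we can choose the injection $A'\to A$ so that $R$ is the sum of a line bundle and a trivial bundle. Then $N'$ is a sum of line bundles with classes
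$$a(\xi+\kappa h),\ a\xi,\ \dots,\ a\xi,\ -b\xi,$$
and $\lambda'=u\xi$.

Let $j=(j_1,\dots,j_r)$ be integers with sum zero and $|j_i|\le m$ for $i<r$. Square the $i$-th summand $s+j_i$ times, and replace $L'$ by its $2^s$-th power. The resulting pair is induced by a map $\phi_j:\PP(N)\to\FB$. Put
$$\omega_j=\int_{\PP(N)}c_{r-1}(\CE)\,\phi_j^*o\ \in\ \pi_{D-1}F,$$
and let $\Lambda$ be the subgroup generated by the $\omega_j$. By Lemma \ref{transfer}(1), each $\theta\iota\omega_j$ belongs to $\Obs(F_1,Q)$.

We claim that $F$ is good modulo $\Lambda$. Apply to $o$ a homomorphism $\pi_{D-1}F/\Lambda\to\Q$. We get a class $f\in H^D(\FB,\Q)$ for which all the corresponding integrals vanish, and we must show that $f=0$. Write $f$ as a homogeneous polynomial $f(y_1,\dots,y_r;\lambda)$ of degree $m$, symmetric in the Chern roots $y_i$. We have $c_{r-1}(\CE)=a^{r-1}\xi^{r-2}(\xi+\kappa h)$ and $p_*\xi^{r-1+i}=(-h)^i$. So for any form $\varphi(\xi,h)$ of degree $m$,
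$$p_*(c_{r-1}(\CE)\varphi)=a^{r-1}\big(\kappa\varphi(0,1)-(\kappa-1)\varphi(-1,1)\big)h^m.$$
Put $z_i=2^{j_i}$ and $(n_1,\dots,n_r)=(a(\kappa-1),-a,\dots,-a,b)$, so that $\prod n_i=(-u)^r$. The vanishing of the integrals says that
\begin{equation}\label{grid}
(\kappa-1)f(n_1z_1,\dots,n_rz_r;-u)=\kappa f(a\kappa z_1,0,\dots,0;0).
\end{equation}
After substituting $z_r=(z_1\cdots z_{r-1})^{-1}$, both sides are Laurent polynomials with exponents between $-m$ and $m$ in each variable. They agree on a grid with $2m+1$ values of each variable, so \eqref{grid} is an identity. Thus $f(y;-u)=Cy_1^m$ on the hypersurface $\prod y_i=(-u)^r$, for a constant $C$. Symmetry gives $Cy_1^m=Cy_2^m$ there, so $C=0$. By homogeneity $f$ vanishes on the irreducible hypersurface $\prod y_i=\lambda^r$. This proves the claim. By (B), the model $F_1$ is good modulo $\Lambda_1=\theta\iota\Lambda$.

\emph{Step 3: killing $\Lambda_1$.} The group $\Lambda_1$ is generated by elements $\omega\in\Obs(F_1,Q)$. Each is the boundary value of a section over the complement of a ball in $Q$. By Step 1, the bundle $N$ on $Q$ is the pullback of $N_{rm}$ by a map $Q\to\Gamma_{rm}$. So this section is a map from the complement of the ball to $F_1[m]$, and it shows that $\iota\omega$ is zero in the homology of $F_1[m]$. By Lemma \ref{transfer}(2), the image of $\Lambda_1$ in $\pi_{D-1}F_2$ is torsion, where $F_2=F_1[m]^+$. By (B), the model $F_2$ is good modulo $0$. By (A), a model $F_2^+$ has a section over $K$. \qed

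\section{Set-theoretic complete intersections}\label{S5}

We can now prove the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{local}]
Let $U$ be the base and suppose that $qc_r(N)=0$. Topologically, $N$ is pulled back from a finite skeleton $K$ of the homotopy fibre of $qc_r:BU(r)\to K(\Z,2r)$. Take $L$ trivial. By Theorem \ref{exist}, some model $(F,J)$ has a section over $K$.

Choose an equivariant vector bundle $\CU$ on $F$ with an equivariant map $\CU\to J$ whose image generates $J$. Then $\Bl_J$ is closed in $\Proj\Sym\CU\times\C^r$, and $\CO(1)=\CO(-E)$. The fibres of the divisor $E$ over $F$ have dimension exactly $r-1$. By \eqref{model}, we have $\xi^r=-k^rc_r(N)=0$ in the rational cohomology of $E(N,L)$ over $K$. By Corollary \ref{lift}, the bundle $W(N,L)$ has a continuous section over $K$, and hence over $U$. By Proposition \ref{Woka} and Theorem \ref{oka}, it has a holomorphic section over $U$.

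The images of the forms $f_i$ in $J^d$ and $J^e$ define an invariant map $\Phi:W\times\C^r\to\C^r$. On the blow-up, its zero set is the disjoint union of $E$ and the closed set $\{f_1=\dots=f_r=0\}$. By properness, $W\times0$ is open and closed in $\Phi^{-1}(0)$. So the multiplicity at the origin is locally constant on $W$, and $W$ is connected. Composing $\Phi$ with the holomorphic section gives the required map on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $q[X]=0$. If $r=1$, then $\CO(qX)$ is trivial and we are done. Let $r\ge2$, and let $I$ be the ideal of $X$. The bundle $I/I^2$ extends to a bundle $N^*$ on a Stein neighbourhood $U$ of $X$ \cite{Siu}. By Cartan's Theorem B and Nakayama's lemma, after shrinking $U$ we get a surjection $N^*\to I$. Thus $X$ is the zero scheme of a section $\sigma$ of $N$, and $c_r(N)=[X]|_U$ is torsion.

Let $\Phi$ be as in Theorem \ref{local}, with multiplicity $\mu$. Near $X$, the components of $\Phi\circ\sigma$ generate an ideal with zero set $X$. Extend it by the unit ideal to an ideal $I'\subset\CO_Y$. Its cycle class is $\mu[X]$.

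It remains to make the equations global, for which we follow Boraty\'nski \cite{Bo}. Lift the $r$ generators of $I'/I'^2$ to global sections $h_i$ of $I'$. Then $V(I')$ is open and closed in $V(h_1,\dots,h_r)$. So there are holomorphic functions $z,g_i$ on $Y$ with $\sum h_ig_i=z(1-z)$ and $I'=(h_1,\dots,h_r,z)$. They define a holomorphic map
$$\varphi:Y\to Q_{2r}=\Big\{\sum_{i=1}^r x_iy_i=z(1-z)\Big\}.$$
The quadric is homotopy equivalent to $S^{2r}$, and its top cohomology is generated by the class of $B=\{x=0,\ z=0\}$. We have $\varphi^{-1}(B)=V(I')$, so $\varphi^*[B]=\mu[X]$.

Let $k$ be a multiple of $(r-1)!$. By A.~A.~Suslin's theorem \cite{Su}, the unimodular row $(x_1^k,x_2,\dots,x_r)$ on $\{z(1-z)\ne0\}$ is the first row of an invertible matrix. Use this matrix to glue the row on $\{z\ne1\}$ to $(1,0,\dots,0)$ on $\{z\ne0\}$. We get a bundle $P_k$ of rank $r$ on $Q_{2r}$, with a section vanishing exactly on $B$, and $c_r(P_k)=k[B]$.

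By Lemma \ref{scale}, a high skeleton $K$ of $K(\Z,2r)$ carries a bundle of rank $r$ whose top Chern class is $a^r$ times the fundamental class, where $a$ is divisible by $(r-1)!$. Let $\chi:Q_{2r}\to K$ classify $q[B]$. Bundles of rank $r$ on $S^{2r}$ are determined by $c_r$. So for $k=qa^r$ the bundle $P_k$ is topologically a pullback by $\chi$. The map $\chi\varphi$ is null-homotopic, because $q\mu[X]=0$. Hence $\varphi^*P_k$ is topologically trivial, and it is holomorphically trivial by Theorem \ref{oka}. The $r$ components of its section have zero set $X$.

(2) Suppose that $X$ is irreducible and is the zero set of $r$ functions. The class of their zero scheme is a positive multiple of $[X_{\mathrm{red}}]$, and it equals $c_r(\CO_Y^r)=0$. As $[X]$ is also a multiple of $[X_{\mathrm{red}}]$, it is torsion.
\end{proof}

\subsection{Consequences}
The first corollary removes the bound on $\dim X$ in Theorem \ref{BF} for ambient manifolds, as well as the hypothesis on $c_1^2$.

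\begin{corollary}
Let $X$ be an equidimensional closed local complete intersection in a Stein manifold $Y$. If $Y=\C^n$, or if $\dim Y>2\dim X$, then $X$ is a holomorphic set-theoretic complete intersection.
\end{corollary}

\begin{proof}
A Stein manifold has no cohomology above its complex dimension. So in both cases $H^{2r}(Y,\Z)=0$, where $r\geq1$ is the codimension.
\end{proof}

\begin{corollary}
Let $A$ be a smooth complex affine domain, and let $I\subset A$ be a local complete intersection ideal of pure height $r$ whose class in $\mathrm{CH}^r(\mathrm{Spec}\,A)$ is torsion. Then $V(I)$ is the zero set of $r$ holomorphic functions on the complex points of $\mathrm{Spec}\,A$.
\end{corollary}

\begin{proof}
The cohomology class of $V(I)$ is the image of its Chow class.
\end{proof}

Thus a counterexample over $\C$ to the polynomial form of Question \ref{Q}, if one exists, cannot be detected by any obstruction that also applies to holomorphic equations.

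\end{document}
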